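\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb,thmtools}
\usepackage[numbers,sort&compress]{natbib}
\usepackage{hyperref}
\usepackage[capitalise,noabbrev,nameinlink]{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\J}{\mathcal J}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\ac}{\mathrm{ac}}

\begin{document}

\title[The Kato--Rosenblum theorem for groups]
{The Kato--Rosenblum theorem for finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an infinite finitely generated group and let $2\leqslant p<\infty$.
We prove that the absolutely continuous parts of unitary representations of $\Gamma$ are invariant under Schatten $p$-class perturbations if and only if the first reduced $\ell^p$-cohomology of $\Gamma$ vanishes and $\Gamma$ does not have polynomial growth of degree at most $p$.
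In that case complete wave operators exist.
Otherwise the regular representation has arbitrarily small perturbations that are singular, and irreducible if $\Gamma$ is ICC.
Invariance under trace-class perturbations holds whenever the first $\ell^2$-Betti number of $\Gamma$ is zero.
We also solve Halmos's eighth problem for normed ideals: the reducible operators are dense in the norm of an ideal if and only if that ideal is not contained in the Macaev ideal.
In particular, they are not dense in the Schatten $p$-norm for any finite $p$.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Weyl, von Neumann and Kuroda \cite{Kuroda}, a self-adjoint operator can be diagonalized modulo any normed ideal other than the trace class.
The exception is explained by the Kato--Rosenblum theorem \cite{Kato,Rosenblum}: for a trace-class perturbation, wave operators exist and identify the absolutely continuous parts.
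For commuting $n$-tuples the dividing line depends on $n$.
After work of Voigt \cite{Voigt} on Schatten classes, Voiculescu \cite{V79,V81} proved that the absolutely continuous part is invariant modulo the Lorentz ideal $\mathcal C_n^-$, and Bercovici and Voiculescu \cite{BV} showed that this ideal is optimal.
In their unitary forms, all these results concern representations of $\mathbb Z^n$.

Ma, Shi and Wang \cite{MSW} recently found a free counterpart.
They showed that the free group factor survives as a direct summand under trace-class perturbations of a free semicircular family, although its multiplicity can change.
They deduced that the irreducible operators are not dense in the trace-class norm.
Thus the abelian and free cases behave differently, and one may ask which property of a group is responsible for the Kato--Rosenblum theorem.
We answer this question for all finitely generated groups and all Schatten classes with $p\geqslant2$.

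Throughout, $\Gamma$ is an infinite group with a finite symmetric generating set $S$, and $\lambda$ is its left regular representation.
Representations are unitary and act on separable Hilbert spaces.
For a representation $\pi$, let $\HH_{\ac}(\pi)$ be the closed span of the ranges of all bounded intertwiners from $\lambda$ to $\pi$.
The restriction $\pi_{\ac}$ of $\pi$ to this space is the \emph{absolutely continuous part} of $\pi$, and $\pi$ is \emph{singular} if $\HH_{\ac}(\pi)=0$.
For $\mathbb Z^n$ these are the usual notions.

Let $\J$ be a normed ideal, by which we mean a symmetrically normed ideal in which the finite-rank operators are dense.
The main examples are the Schatten classes $\mathcal S_p$ and the Lorentz ideals $\mathcal C_p^-$, whose norms are given in terms of singular values by
\begin{equation*}
\|K\|_p^-=\sum_{k\geqslant1}s_k(K)\,k^{-1+1/p}\qquad(1\leqslant p\leqslant\infty).
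\end{equation*}
The ideal $\mathcal C_\infty^-$ is the \emph{Macaev ideal}. It contains $\mathcal S_p$ for every finite $p$.
For two representations on the same space, we write $\pi\equiv\sigma\pmod\J$ if $\pi(s)-\sigma(s)\in\J$ for all $s\in S$.
We say that $\Gamma$ has the \emph{Kato--Rosenblum property modulo $\J$} if $\pi_{\ac}$ and $\sigma_{\ac}$ are unitarily equivalent whenever $\pi\equiv\sigma\pmod\J$.

Let $\ell_\J$ be the sequence space associated with $\J$.
For a function $f$ on $\Gamma$, put $\nabla f(s,g)=f(sg)-f(g)$, and let
\begin{equation*}
D_\J(\Gamma)=\{f\colon\Gamma\to\mathbb C\mid\nabla f\in\ell_\J(S\times\Gamma)\}.
\end{equation*}
For $\J=\mathcal S_p$ we write $D_p(\Gamma)$.
The first reduced $\ell^p$-cohomology $\overline H{}^1(\Gamma,\ell^p)$ is the quotient of $D_p(\Gamma)$ by the closure of $\ell^p(\Gamma)+\mathbb C$ in the seminorm $\|\nabla f\|_p$.

\begin{theorem}\label{thm main}
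Let $\J=\mathcal S_p$ with $2\leqslant p<\infty$, or $\J=\mathcal C_p^-$ with $2<p\leqslant\infty$.
The following statements are equivalent.
\begin{enumerate}
\item $\Gamma$ has the Kato--Rosenblum property modulo $\J$.
\item Whenever $\pi\equiv\sigma\pmod\J$, the norm limit
\begin{equation}\label{equ wave}
Wv=\lim_{g\to\infty}\pi(g)^{-1}\sigma(g)v\qquad(v\in\HH_{\ac}(\sigma))
\end{equation}
exists and defines a unitary intertwiner from $\sigma_{\ac}$ onto $\pi_{\ac}$.
\item No singular representation $\pi$ satisfies $\pi\equiv\lambda\pmod\J$.
\item Every function in $D_\J(\Gamma)$ is bounded.
\end{enumerate}
For $\J=\mathcal S_p$, they are also equivalent to the following statement.
\begin{enumerate}
\item[(5)] $\overline H{}^1(\Gamma,\ell^p)=0$, and $\Gamma$ does not have polynomial growth of degree at most $p$.
\end{enumerate}
\end{theorem}

Here $g\to\infty$ means that $g$ leaves every finite set.
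For $p=2$, condition (5) says that the first $\ell^2$-Betti number $\beta_1^{(2)}(\Gamma)$ is zero and that $\Gamma$ is not virtually $\mathbb Z$ or $\mathbb Z^2$.

When (4) fails, a theorem of Weyl--von Neumann type holds, with no restriction on the ideal.
The representations congruent to $\lambda$ modulo $\J$ form a complete metric space for the distance $\max_{s\in S}\|\pi(s)-\sigma(s)\|_\J$.
Let $\X_\J$ be the closure of the set of those that are unitarily equivalent to $\lambda$.
Recall that $\Gamma$ is ICC if all its nontrivial conjugacy classes are infinite.

\begin{theorem}\label{thm singular}
Let $\J$ be any normed ideal.
If $D_\J(\Gamma)$ contains an unbounded function, then the singular representations form a residual subset of $\X_\J$, and so do the irreducible ones when $\Gamma$ is ICC.
Conversely, if $1<p<\infty$ and $\X_{\mathcal S_p}$ contains a singular representation, then $D_p(\Gamma)$ contains an unbounded function.
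\end{theorem}

For commuting tuples, the dividing line is detected by Voiculescu's quasicentral modulus $k_\J$.
He showed that $k_\J(\lambda(S))$ is a capacity of the Cayley graph \cite{V19,V21}.
This capacity is positive for every nonamenable group and every Schatten class.
However, \Cref{thm singular} applies to closed hyperbolic surface groups for every $p>1$, so the modulus does not decide the question for general groups.
In the direction of rigidity, Puschnigg \cite{Puschnigg} proved that higher rank lattices have vanishing first cohomology with coefficients in $\mathcal S_p$ for $1<p<\infty$.
Gamm and Thom \cite{GT} have studied deformations of the regular representation by means of $L^2$-cohomology.

For the trace class we obtain the following extension of the classical theorem.

\begin{theorem}\label{thm trace}
If $\beta_1^{(2)}(\Gamma)=0$, then $\Gamma$ has the Kato--Rosenblum property modulo the trace class.
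\end{theorem}

This covers all amenable groups \cite{CG} and all groups with property (T) \cite{BeV}.
The conclusion fails for groups with infinitely many ends, by \Cref{prop ends}.
We do not obtain a complete criterion for $p<2$.
For example, the trace-class case is left open for one-ended groups with $\beta_1^{(2)}>0$.
For many groups, however, our results locate the dividing line exactly.

\begin{corollary}\label{cor examples}
Let $\J$ be a normed ideal and $1\leqslant p<\infty$.
\begin{enumerate}
\item A group of polynomial growth of degree $d\geqslant3$ has the Kato--Rosenblum property modulo $\J$ if and only if $\J\subseteq\mathcal C_d^-$.
\item The fundamental group of a closed hyperbolic $n$-manifold, $n\geqslant3$, has the property modulo $\mathcal S_p$ if and only if $p\leqslant n-1$.
\item Groups of intermediate growth and polycyclic groups of exponential growth have the property modulo every $\mathcal S_p$.
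\item A product of two nonamenable groups has the property modulo $\mathcal C_\infty^-$. No infinite finitely generated group has it modulo an ideal not contained in $\mathcal C_\infty^-$.
\end{enumerate}
\end{corollary}

Our last result concerns single operators on an infinite-dimensional Hilbert space.
Halmos \cite{H68} proved that the irreducible operators are norm dense.
This remains true in $\mathcal S_p$ for $p>1$ \cite[Lemma~4.33]{Herrero} and fails for $p=1$ \cite{MSW}.
His eighth problem \cite{H70} asked whether the reducible operators are norm dense, and Voiculescu \cite{V76} proved that they are.
We determine the answer for every normed ideal.

\begin{theorem}\label{thm reducible}
Let $\J$ be a normed ideal.
Every operator has reducible perturbations of arbitrarily small $\J$-norm if and only if $\J\not\subseteq\mathcal C_\infty^-$.
Moreover, there is an operator $T$ such that, for every $K\in\mathcal C_\infty^-$, each reducing subspace of $T+K$ has finite dimension or finite codimension, and $T+K$ is irreducible when $\|K\|_\infty^-$ is sufficiently small.
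\end{theorem}

\Cref{sec pre} fixes notation.
In \Cref{sec wave}, we show that condition (4) forces vector-valued functions to converge at infinity, and we construct the wave operators.
In \Cref{sec singular}, an unbounded function is used to build operators that almost commute with $\lambda$, and a category argument completes the proofs of \Cref{thm main,thm singular}.
\Cref{sec critical} contains the proofs of \Cref{thm trace} and \Cref{cor examples}.
We prove \Cref{thm reducible} in \Cref{sec reducible}.

\section{Preliminaries}\label{sec pre}

\subsection{Normed ideals}

We refer to \cite{GK} for normed ideals, and use the same notation for operators between different spaces.
The norm of $\ell_\J$ is monotone and invariant under permutations, and the finitely supported functions are dense in $\ell_\J$.
Let $\varphi_\J(N)$ be the $\J$-norm of a projection of rank $N$, normalized so that $\varphi_\J(1)=1$.
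We call $\J$ \emph{admissible} if there is a constant $C$ such that
\begin{equation*}
\bigl\|(\|Ke_k\|)_k\bigr\|_\J\leqslant C\|K\|_\J
\end{equation*}
for every $K\in\J$ and every orthonormal basis $\{e_k\}$.
Our proof that (1)--(4) in \Cref{thm main} are equivalent works for all admissible ideals.

\begin{lemma}\label{lem admissible}
The ideals in \Cref{thm main} are admissible.
Every admissible ideal satisfies $\varphi_\J(N)=O(\sqrt N)$.
\end{lemma}

\begin{proof}
For $2\leqslant p<\infty$, Jensen's inequality gives $\sum_k\|Ke_k\|^p\leqslant\operatorname{Tr}|K|^p$.
For $K\in\mathcal C_p^-$, put $t_N=s_N(K)-s_{N+1}(K)$.
The Schmidt expansion gives partial isometries $V_N$ of rank $N$ such that
\begin{equation}\label{equ layers}
K=\sum_Nt_NV_N,\qquad\|K\|_p^-=\sum_Nt_N\|V_N\|_p^-.
\end{equation}
So it suffices to consider $V_N$.
The $k$-th largest of the numbers $\|V_Ne_j\|$ is at most $\min\{1,\sqrt{N/k}\}$.
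For $2<p\leqslant\infty$ we have
\begin{equation*}
\sum_{k>N}\sqrt{N/k}\;k^{-1+1/p}\leqslant C_pN^{1/p}\leqslant C_p\|V_N\|_p^-.
\end{equation*}
This proves the first assertion.
For the second, apply the definition to the rank-one operator $\xi\mapsto\langle\xi,e_1+\cdots+e_N\rangle e_1$.
\end{proof}

\subsection{Absolutely continuous representations}

Let $\M=\lambda(\Gamma)''$ and let $\tau$ be its canonical trace.
We identify $\ell^2(\Gamma)$ with $L^2(\M,\tau)$, and $g\in\Gamma$ with $\lambda(g)\in\M$.
The commutant of $\M$ consists of the operators $R_y\xi=\xi y$ with $y\in\M$.

Call $v$ a \emph{bounded vector} for $\pi$ if $\delta_g\mapsto\pi(g)v$ extends to a bounded operator on $\ell^2(\Gamma)$.
Equivalently, $v=Y\delta_e$ for an intertwiner $Y$ from $\lambda$ to $\pi$.
Since $Y\delta_h=YR_h\delta_e$, the bounded vectors form a dense subspace of $\HH_{\ac}(\pi)$.
In particular, $\HH_{\ac}(\pi)$ does not change when $\pi$ is restricted to a subgroup of finite index.
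By polar decomposition, $\pi_{\ac}$ is the largest subrepresentation of $\pi$ that embeds in a multiple of $\lambda$.

\subsection{A length function}

Let $|g|$ be the word length, and define
\begin{equation*}
d_\J(g)=\sup\{|f(g)-f(e)|\colon\|\nabla f\|_\J\leqslant1\}\leqslant|g|.
\end{equation*}
Right translations preserve $\|\nabla f\|_\J$.
Hence $d_\J(gh^{-1})$ is the supremum of $|f(g)-f(h)|$ over the same set of functions, and
\begin{equation*}
d_\J(g^{-1})=d_\J(g),\qquad d_\J(gh)\leqslant d_\J(g)+d_\J(h).
\end{equation*}
The functions in $D_\J(\Gamma)$ that vanish at $e$ form a Banach space under $\|\nabla f\|_\J$.
By the uniform boundedness principle, every function in $D_\J(\Gamma)$ is bounded if and only if $d_\J$ is bounded.

\section{Wave operators}\label{sec wave}

\subsection{Limits at infinity}

We first pass from boundedness to convergence.

\begin{lemma}\label{lem limit}
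Suppose that $\varphi_\J(N)/N\to0$ and that $d_\J$ is bounded.
Let $F$ be a function from $\Gamma$ to a Hilbert space such that $(s,g)\mapsto\|\nabla F(s,g)\|$ belongs to $\ell_\J$.
Then $F(g)$ converges in norm as $g\to\infty$.
\end{lemma}

\begin{proof}
Let $C=\sup d_\J$.
We begin with a scalar function $f\in D_\J(\Gamma)$, and put $b_g(h)=f(gh)-f(h)$.
Given $\varepsilon>0$, write $\nabla f=a+a'$, where $a$ is finitely supported and $\|a'\|_\J\leqslant\varepsilon$.
Let $h_1,\ldots,h_N\in\Gamma$ be distinct and let $|c_i|=1$.
The right translates of a point of $S\times\Gamma$ by the $h_i^{-1}$ are distinct.
Therefore the gradient of $\sum_ic_if(\,\cdot\,h_i)$ has norm at most $\|a\|_1\varphi_\J(N)+\varepsilon N$.
Evaluating this function at $g$ and $e$, with suitable $c_i$, gives
\begin{equation*}
\sum_{i=1}^N|b_g(h_i)|\leqslant C\bigl(\|a\|_1\varphi_\J(N)+\varepsilon N\bigr).
\end{equation*}
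Hence there is a sequence $t_N\to0$ such that every $b_g$ lies in
\begin{equation*}
\mathcal B=\Bigl\{b\colon\Gamma\to\mathbb C\Bigm|\sum_{h\in E}|b(h)|\leqslant Nt_N\text{ for all }N\text{ and all }E\text{ with }|E|=N\Bigr\}.
\end{equation*}
The set $\mathcal B$ is a bounded convex subset of $c_0(\Gamma)$ and is compact for pointwise convergence.
It is therefore weakly compact.
The maps $u\mapsto u(g\,\cdot)+b_g$ form a group of affine isometries of $c_0(\Gamma)$, and they send $b_k$ to $b_{kg}$.
By the Ryll-Nardzewski theorem, they have a common fixed point $u$ in the closed convex hull of $\{b_k\}$.
The fixed-point equations say that $f+u$ is constant.
Thus $f$ has a limit $f(\infty)$.

The functional $\nabla f\mapsto f(e)-f(\infty)$ has norm at most $C$.
By the Hahn--Banach theorem and translation, there is a function $\theta$ on $S\times\Gamma$ such that $\sum|\theta a|\leqslant C\|a\|_\J$ for all $a\in\ell_\J$, and
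\begin{equation}\label{equ flow}
f(g)-f(\infty)=\sum_{s,h}\theta(s,h)\nabla f(s,hg)\qquad(f\in D_\J(\Gamma),\ g\in\Gamma).
\end{equation}
The sum of $|\theta|$ over any $N$ points is at most $C\varphi_\J(N)=o(N)$, so $\theta$ vanishes at infinity.
Put $\omega_a(g)=\sum_{s,h}|\theta(s,h)a(s,hg)|$.
Then $\omega_a(g)\to0$ as $g\to\infty$ for finitely supported $a$, and by density for all $a\in\ell_\J$.
Take $a(s,g)=\|\nabla F(s,g)\|$, and apply \eqref{equ flow} to $\langle F(\cdot),\eta\rangle$ for unit vectors $\eta$.
This gives $\|F(g)-F(g')\|\leqslant\omega_a(g)+\omega_a(g')$, and the lemma follows.
\end{proof}

With \Cref{lem limit} in hand, the next lemma is standard; compare \cite{Gournay}.

\begin{lemma}\label{lem cohomology}
Let $1<p<\infty$.
Every function in $D_p(\Gamma)$ is bounded if and only if condition $(5)$ of \Cref{thm main} holds.
\end{lemma}

\begin{proof}
Suppose that (5) holds.
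By Gromov's theorem on polynomial growth and Varopoulos's Sobolev inequality \cite[Chapter~VI]{VSC}, there are $q,C<\infty$ such that $\|f\|_q\leqslant C\|\nabla f\|_p$ for finitely supported $f$.
Since $\overline H{}^1(\Gamma,\ell^p)=0$, it follows that $D_p(\Gamma)\subseteq\ell^q(\Gamma)+\mathbb C$.

Conversely, suppose that every $f\in D_p(\Gamma)$ is bounded.
By \Cref{lem limit}, we may subtract a constant from $f$ so that it vanishes at infinity.
The functions $f_t=(1-t/|f|)_+f$ are finitely supported, tend pointwise to $f$ as $t\downarrow0$, and satisfy $|\nabla f_t|\leqslant|\nabla f|$.
Hence $\|\nabla(f_t-f)\|_p\to0$, and $\overline H{}^1(\Gamma,\ell^p)=0$.
If $\Gamma$ had growth of degree at most $p$, summation over dyadic annuli would show that the unbounded function $\log\log(3+|g|)$ belongs to $D_p(\Gamma)$.
\end{proof}

\subsection{Existence and completeness}

The following argument is a version of Cook's method, with \Cref{lem limit} in place of integration in time.

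\begin{proposition}\label{prop wave}
If $\J$ is admissible and $d_\J$ is bounded, then condition $(2)$ of \Cref{thm main} holds.
\end{proposition}

\begin{proof}
Let $v=Y\delta_e$, where $Y$ intertwines $\lambda$ and $\sigma$, and put $F(g)=\pi(g)^{-1}\sigma(g)v$.
Then
\begin{equation*}
\|\nabla F(s,g)\|=\|(\sigma(s)-\pi(s))Y\delta_g\|.
\end{equation*}
This function belongs to $\ell_\J$, since $(\sigma(s)-\pi(s))Y\in\J$ and $\J$ is admissible.
By \Cref{lem admissible,lem limit}, the limit \eqref{equ wave} exists for bounded vectors.
By density it exists on $\HH_{\ac}(\sigma)$, and $W$ is an isometry.

The identity $\pi(g)^{-1}\sigma(g)\sigma(h)=\pi(h)\pi(gh)^{-1}\sigma(gh)$ gives $W\sigma(h)=\pi(h)W$.
Hence the range of $W$ lies in $\HH_{\ac}(\pi)$.
Let $W'$ be obtained by exchanging $\pi$ and $\sigma$.
Since
\begin{equation*}
\|\sigma(g)^{-1}\pi(g)Wv-v\|=\|Wv-\pi(g)^{-1}\sigma(g)v\|\to0,
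\end{equation*}
we have $W'W=I$. By symmetry, $WW'=I$.
\end{proof}

\subsection{Nonamenable groups}

For representations $\pi,\sigma$ and an operator $X$ from the space of $\sigma$ to that of $\pi$, put
\begin{equation*}
\Phi(X)=\frac1{|S|}\sum_{s\in S}\pi(s)^{-1}X\sigma(s),
\qquad
\Delta(X)=\max_{s\in S}\|\pi(s)X-X\sigma(s)\|_\infty^-.
\end{equation*}
Thus $\Phi^n(X)$ is the mean of $\pi(g)^{-1}X\sigma(g)$ at the $n$-th step of the simple random walk.
The probability that this step lies in a given finite set tends to zero.

\begin{lemma}\label{lem average}
Suppose that $\Gamma$ is nonamenable and $\sigma=\sigma_{\ac}$.
Then $\|\Phi^n(K)\|\to0$ for every compact $K$.
If $\Delta(X)<\infty$, then $\Phi^n(X)$ converges in norm to an operator $E(X)$.
The difference $X-E(X)$ is compact and has norm at most $C\Delta(X)$, where $C$ depends only on $\Gamma$ and $S$.
\end{lemma}

\begin{proof}
By Fell's absorption principle, $\pi\otimes\overline\sigma$ embeds in a multiple of $\lambda$.
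So the norm of $\Phi$ on $\mathcal S_2$ is at most $r=\||S|^{-1}\sum_s\lambda(s)\|$, and $r<1$ by Kesten's theorem.
Also, $\Phi$ is a contraction in the operator norm.
For a partial isometry $V_N$ of rank $N$, it follows that
\begin{equation*}
\sum_{n\geqslant0}\|\Phi^n(V_N)\|\leqslant\sum_{n\geqslant0}\min\{1,r^n\sqrt N\}\leqslant C\sum_{k=1}^N\frac1k.
\end{equation*}
By \eqref{equ layers}, $\sum_n\|\Phi^n(K)\|\leqslant C\|K\|_\infty^-$ for all $K\in\mathcal C_\infty^-$.
The first assertion follows by density.
The others follow by taking $K=\Phi(X)-X$.
\end{proof}

In particular, no singular part can be created in the following situation.

\begin{corollary}
Under the hypotheses of \Cref{prop wave}, suppose that $\Gamma$ is nonamenable, $\sigma=\sigma_{\ac}$, and $\pi\equiv\sigma\pmod\J$.
Then $\pi=W\sigma W^*$, where $W$ is unitary and $W-I$ is compact.
\end{corollary}

\begin{proof}
\Cref{lem radial} below gives $\J\subseteq\mathcal C_\infty^-$, so $\Delta(I)<\infty$.
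By \eqref{equ wave}, $W=E(I)$.
Thus $W$ is an isometry of Fredholm index zero.
\end{proof}

The next proposition will give the converse in \Cref{thm singular} for $p<2$.

\begin{proposition}\label{prop closed}
Suppose that $\Gamma$ is nonamenable, $1<p<\infty$, and every function in $D_p(\Gamma)$ is bounded.
Then every $\pi\in\X_{\mathcal S_p}$ is unitarily equivalent to $\lambda$.
\end{proposition}

\begin{proof}
Let $u$ be a unitary with $\delta=\max_s\|[\lambda(s),u]\|_p<\infty$.
For $a,b\in\Gamma$, the function $g\mapsto\langle u\delta_{ga},\delta_{gb}\rangle$ has gradient
$\langle(\lambda(s)^{-1}u\lambda(s)-u)\delta_{ga},\delta_{gb}\rangle$, which belongs to $\ell^p$.
By \Cref{lem limit}, $\lambda(g)^{-1}u\lambda(g)$ converges weakly as $g\to\infty$.
Replacing $g$ by $gh$ shows that the limit lies in $\M'$.
This limit equals $E(u)$, where $\Phi$ is formed with both representations equal to $\lambda$.
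By \Cref{lem average}, $\|u-E(u)\|\leqslant C\delta$, with $C$ independent of $u$.
If $C\delta<1$, then the polar part of $E(u)$ is a unitary in $\M'$ within distance $2C\delta$ of $u$.

Now write $\pi=\lim_ku_k\lambda u_k^*$, where consecutive terms are at distance at most $2^{-k}/C$.
Apply the preceding paragraph to $u_k^*u_{k+1}$.
After multiplying the $u_k$ successively on the right by unitaries in $\M'$, we have $\|u_{k+1}-u_k\|\leqslant2^{1-k}$.
The norm limit of $u_k$ conjugates $\lambda$ to $\pi$.
\end{proof}

For direct products, we adapt the familiar cohomological device of using one factor to control the other.

\begin{proposition}\label{prop product}
Let $\Gamma=\Gamma_1\times\Gamma_2$ with both factors nonamenable, and let $S$ be a union of generating sets of the factors.
Suppose that the restrictions of $\sigma$ to $\Gamma_1$ and $\Gamma_2$ are absolutely continuous.
If $\Delta(X)<\infty$, then there is an intertwiner $Y$ from $\sigma$ to $\pi$ such that $X-Y$ is compact and $\|X-Y\|\leqslant C\Delta(X)$.
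\end{proposition}

\begin{proof}
Let $\Phi_i$ and $E_i$ be the maps of \Cref{lem average} for $\Gamma_i$.
For $t\in S\cap\Gamma_2$, we have
\begin{equation*}
\pi(t)\Phi_1^n(X)-\Phi_1^n(X)\sigma(t)=\Phi_1^n\bigl(\pi(t)X-X\sigma(t)\bigr)\to0.
\end{equation*}
Thus $E_1(X)$ intertwines the actions of $\Gamma_2$.
Likewise, $E_2(X)$ intertwines those of $\Gamma_1$.
The operator $E_1(X)-E_2(X)$ is compact and fixed by $\Phi_1$, so it is zero.
Take $Y=E_1(X)$.
\end{proof}

\section{Singular perturbations}\label{sec singular}

In this section $\J$ is an arbitrary normed ideal.
For an operator $A$, write
\begin{equation*}
\partial_\pi(A)=\max_{s\in S}\|[\pi(s),A]\|_\J.
\end{equation*}
Since $S$ is symmetric, $\partial_\pi(A^*)=\partial_\pi(A)$.
If $M_f$ denotes multiplication by a bounded function $f$ on $\Gamma$, then
\begin{equation}\label{equ Mf}
\partial_\lambda(M_fR_y)\leqslant\|\nabla f\|_\J\,\|y\|\qquad(y\in\M).
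\end{equation}
When $d_\J$ is unbounded, we use \eqref{equ Mf} to construct operators that almost commute with the generators but have a large commutator with some contraction in $\M$.

\subsection{Cutoff functions}

\begin{lemma}\label{lem cutoff}
Let $F\subseteq\Gamma$ be a finite set containing $e$, let $N\geqslant1$, and let $\varepsilon>0$.
There is $L>0$ with the following property.
If $g_0=e$ and $d_\J(g_i)\geqslant d_\J(g_{i-1})+L$ for $1\leqslant i\leqslant N$, then there are functions $f_1,\ldots,f_N\geqslant0$ such that
\begin{equation*}
\sum_if_i\leqslant1,\qquad f_i|_F=0,\qquad f_i|_{Fg_iF}=1,\qquad\sum_i\|\nabla f_i\|_\J\leqslant\varepsilon.
\end{equation*}
\end{lemma}

\begin{proof}
Let $m=\max_Fd_\J$, $L>4m$, and $B_i=Fg_iF$ for $0\leqslant i\leqslant N$.
If $a\in B_i$ and $b\in B_j$ with $i\neq j$, then $d_\J(ab^{-1})\geqslant L-4m$.
So there is a function $h_{a,b}$ with $h_{a,b}(a)=1$, $h_{a,b}(b)=0$, and $\|\nabla h_{a,b}\|_\J\leqslant2/(L-4m)$.
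Replacing it by $\min\{|h_{a,b}|,1\}$, we may assume that it takes values in $[0,1]$.
For $1\leqslant i\leqslant N$, put
\begin{equation*}
h_i=\max_{a\in B_i}\ \min_{b\in B_j,\,j\neq i}h_{a,b},\qquad f_i=h_i\prod_{1\leqslant j<i}(1-h_j).
\end{equation*}
The first three conditions hold.
Moreover, $|\nabla f_i|\leqslant\sum_{a,b}|\nabla h_{a,b}|$, and the number of pairs $(a,b)$ is at most $(N+1)^2|F|^4$.
The last condition therefore holds when $L$ is large.
\end{proof}

\subsection{Almost commuting operators}

The first construction will rule out an absolutely continuous part.

\begin{lemma}\label{lem one-vector}
Suppose that $d_\J$ is unbounded, and let $q\in\M$ be a nonzero projection.
For every $\varepsilon>0$, there are $g\in\Gamma$ and a self-adjoint contraction $A$ on $\ell^2(\Gamma)$ such that
\begin{equation*}
\partial_\lambda(A)\leqslant\varepsilon,\qquad|\langle[\lambda(g),A]q,q\rangle|\geqslant\tau(q)^2/4.
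\end{equation*}
\end{lemma}

\begin{proof}
Let $z$ be the vector of least norm in the closed convex hull of $\{k^{-1}qk\colon k\in\Gamma\}$ in $\ell^2(\Gamma)$.
It is invariant under conjugation, and $\langle z,1\rangle=\tau(q)$.
Hence $\langle z,q\rangle=\|z\|_2^2\geqslant\tau(q)^2$.
Put $\delta=\tau(q)^2/6$.
Choose a finite set $F\ni e$ such that $\|q-M_{1_F}q\|_2\leqslant\delta$ and some convex combination of $\{k^{-1}qk\colon k\in F\}$ lies within $\delta$ of $z$.

Take $g_1$ and $f=f_1$ from \Cref{lem cutoff} with $N=1$.
Since $g_1^{-1}zg_1=z$, there is $k\in F$ such that $h=kg_1$ satisfies $\langle h^{-1}qh,q\rangle\geqslant\tau(q)^2-\delta$.
As $f=1$ on $hF$ and $f=0$ on $F$, we have $\|M_f(hq)-hq\|_2\leqslant\delta$ and $\|M_fq\|_2\leqslant\delta$.
For $A_0=M_fR_h$, it follows that
\begin{equation*}
|\langle[\lambda(h^{-1}),A_0]q,q\rangle|
=|\langle qh,M_f(hq)\rangle-\langle h^{-1}qh,M_fq\rangle|
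\geqslant\tau(q)^2-3\delta=\tau(q)^2/2.
\end{equation*}
By \eqref{equ Mf}, the real or imaginary part of $A_0$ has the required properties.
\end{proof}

For irreducibility we need an estimate that is uniform over pairs of vectors.
We use the noncommutative Khintchine inequality of Lust-Piquard and Pisier \cite{LP}, in the following dual form; see also \cite{PX}.
There is an absolute constant $\kappa$ such that, for $x_i,z_i\in\M$ and independent random signs $\epsilon_i$,
\begin{equation}\label{equ Khintchine}
\Bigl|\sum_{i=1}^N\tau(x_iz_i)\Bigr|
\leqslant\kappa\max\Bigl\{\Bigl\|\sum_ix_ix_i^*\Bigr\|,\Bigl\|\sum_ix_i^*x_i\Bigr\|\Bigr\}^{1/2}\,
\mathbb E\Bigl\|\sum_i\epsilon_iz_i\Bigr\|_{L^1(\M)}.
\end{equation}

\begin{lemma}\label{lem two-vectors}
Suppose that $\Gamma$ is ICC and $d_\J$ is unbounded.
For all unit vectors $v,w\in\ell^2(\Gamma)$ and $\varepsilon>0$, there are a contraction $x\in\M$ and a self-adjoint contraction $A$ on $\ell^2(\Gamma)$ such that
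\begin{equation*}
\partial_\lambda(A)\leqslant\varepsilon,\qquad|\langle[x,A]v,w\rangle|\geqslant1/(20\kappa).
\end{equation*}
\end{lemma}

\begin{proof}
\emph{Step 1: a mixing sequence.}
Let $Q\subseteq\Gamma\setminus\{e\}$ be finite and let $\Omega=\{g\colon d_\J(g)\geqslant L\}$.
If $d_\J(h)\geqslant2L$, then $\Gamma=\Omega\cup h^{-1}\Omega$.
By B.~H.~Neumann's lemma, a group is not a finite union of cosets of subgroups of infinite index, so $\Omega$ is not contained in such a union.
Since $\Gamma$ is ICC, the set $\{g\colon gQg^{-1}\cap Q\neq\varnothing\}$ is a union of this kind.
Hence some $g\in\Omega$ satisfies $gQg^{-1}\cap Q=\varnothing$.
Letting $Q$ and $L$ increase and approximating in $L^2$, we obtain a sequence $h_n$ with
\begin{equation}\label{equ mixing}
d_\J(h_n)\to\infty,\qquad\tau(h_nah_n^{-1}b)\to\tau(a)\tau(b)\quad(a,b\in\M).
\end{equation}
By traciality, the same holds for $h_n^{-1}$.

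\emph{Step 2: choice of spectral projections.}
By density, it suffices to obtain the bound $1/(17\kappa)$ for finitely supported $v$ and $w$.
Let $F\ni e$ be a finite set containing both supports, and regard $v,w$ as elements of $\M$.
The assertion is symmetric in $v$ and $w$, as one sees by taking adjoints.
Let $t_v>0$ be a median of the probability measure $B\mapsto\tau(vv^*\chi_B(vv^*))$, and define $t_w$ in the same way.
We may assume that $t=t_v\leqslant t_w$.
The projections $\alpha=\chi_{[t,\infty)}(ww^*)$ and $\beta=\chi_{[0,t]}(vv^*)$ then satisfy
\begin{equation}\label{equ median}
\tau(ww^*\alpha)\geqslant\tfrac12,\qquad\tau(v^*\beta v)\geqslant\tfrac12,\qquad\tau(\alpha)\|\beta vv^*\|\leqslant\tau(\alpha)t\leqslant1.
\end{equation}

\emph{Step 3: a lower bound in $L^1$.}
For each $N$, choose $g_1,\ldots,g_N$ successively from the sequence $h_n$.
By \eqref{equ mixing}, they can be taken so far along the sequence that the following conditions hold.
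\begin{enumerate}
\item[(a)] \Cref{lem cutoff} applies, with $\varepsilon/\|w\|$ in place of $\varepsilon$, and gives functions $f_1,\ldots,f_N$. Here $\|w\|$ is the norm in $\M$.
\item[(b)] For each $a\in\{ww^*,\alpha,v^*\beta v\}$ and each fixed sign, the $N$ vectors $g_i^{\pm1}ag_i^{\mp1}-\tau(a)$ have pairwise inner products of modulus at most $1/N$.
\item[(c)] Each $\tau(g_i^{-1}v^*\beta vg_i\,ww^*\alpha)$ is within $1/N$ of $\tau(v^*\beta v)\tau(ww^*\alpha)$.
\end{enumerate}
Put
\begin{equation*}
y_i=N^{-1/2}g_iw,\qquad x_i=N^{-1/2}\alpha g_i^{-1}v^*\beta,\qquad z_i=vy_iw^*.
\end{equation*}
These operators have norm $O(N^{-1/2})$.
By (b), as $N\to\infty$ we have the $L^2$-limits
\begin{equation*}
\sum_iy_iy_i^*\to1,\qquad\sum_ix_ix_i^*\to\tau(v^*\beta v)\alpha,\qquad\sum_ix_i^*x_i\to\tau(\alpha)\beta vv^*.
\end{equation*}
Let $q_0,q_1,q_2$ be the spectral projections of these three sums for the interval $[0,2]$.
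All three limits are contractions by \eqref{equ median}, so $\tau(1-q_j)\to0$.
Together with (c) and \eqref{equ median}, this gives
\begin{equation*}
\Bigl|\sum_i\tau(q_1x_iq_2z_i)\Bigr|=\Bigl|\sum_i\tau(x_iz_i)\Bigr|+o(1)\geqslant\frac14-o(1).
\end{equation*}
Apply \eqref{equ Khintchine} to $q_1x_iq_2$ and $z_i$. The maximum there is at most $2$.
We obtain signs $\epsilon_i$ and a contraction $x\in\M$ such that the vector $\zeta=\sum_i\epsilon_ivy_i$ satisfies
\begin{equation}\label{equ zeta}
|\langle x\zeta,w\rangle|=\|\zeta w^*\|_{L^1(\M)}\geqslant\frac1{4\sqrt2\,\kappa}-o(1).
\end{equation}

\emph{Step 4: the operator $A$.}
Let $A_0=\sum_i\epsilon_iM_{f_i}R_{q_0y_i}$.
By (a) and \eqref{equ Mf}, $\partial_\lambda(A_0)\leqslant\varepsilon$.
Since $\sum_if_i^2\leqslant1$, the Cauchy--Schwarz inequality gives
\begin{equation*}
\|A_0\xi\|_2^2\leqslant\sum_i\|\xi q_0y_i\|_2^2\leqslant2\|\xi\|_2^2\qquad(\xi\in\ell^2(\Gamma)).
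\end{equation*}
The vector $vy_i$ is supported in $Fg_iF$, where $f_i=1$.
Therefore
\begin{equation*}
\|A_0v-\zeta\|_2^2\leqslant\sum_i\|v(1-q_0)y_i\|_2^2\leqslant\|v\|^2\|w\|^2\tau(1-q_0)\to0.
\end{equation*}
Finally, $A_0^*w=0$ because every $f_i$ vanishes on $F$.
Hence $\langle[x,A_0]v,w\rangle=\langle x\zeta,w\rangle+o(1)$.
By \eqref{equ zeta}, the real or imaginary part of $A_0/\sqrt2$ gives the bound $1/(16\kappa)-o(1)$.
It remains to take $N$ large.
\end{proof}

\subsection{A category argument}

The use of Baire category to produce singular spectrum is familiar from Simon's work \cite{Simon}.
Here we apply it to spaces of intertwiners.
Fort's theorem \cite{Fort} states that an upper semicontinuous map from a complete metric space to the nonempty compact subsets of a compact metric space is continuous on a residual set.

The unit ball of $\mathcal B(\ell^2(\Gamma))$ is compact and metrizable in the weak-operator topology.
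To $\pi\in\X_\J$ assign the set of contractive intertwiners from $\lambda$ to $\pi$, and also the unit ball of $\pi(\Gamma)'$.
Both maps have closed graph, so they are upper semicontinuous.
Hence there is a residual set $\X_0\subseteq\X_\J$ with the following property.
\begin{enumerate}
\item[$(*)$] Let $\pi\in\X_0$ and let $\pi_k\to\pi$ in $\X_\J$.
Then every contractive intertwiner from $\lambda$ to $\pi$ is a weak limit of contractive intertwiners from $\lambda$ to $\pi_k$, and every contraction in $\pi(\Gamma)'$ is a weak limit of contractions in $\pi_k(\Gamma)'$.
\end{enumerate}

\begin{proposition}\label{prop generic}
Suppose that $d_\J$ is unbounded.
Then every $\pi\in\X_0$ is singular, and it is irreducible if $\Gamma$ is ICC.
\end{proposition}

\begin{proof}
We start with two remarks.
Let $\sigma\in\X_\J$, and let $B$ be a self-adjoint contraction with $\partial_\sigma(B)<\infty$.
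Duhamel's formula gives $\partial_\sigma(e^{itB})\leqslant|t|\partial_\sigma(B)$.
Thus $e^{itB}$ commutes with $\lambda$ modulo $\J$, and conjugation by it is an isometry of $\X_\J$.
In particular, $e^{-itB}\sigma e^{itB}$ belongs to $\X_\J$ and lies within $|t|\partial_\sigma(B)$ of $\sigma$.
Next, Taylor's formula gives
\begin{equation}\label{equ Taylor}
\|e^{-itB}xe^{itB}-x-it[x,B]\|\leqslant2t^2\qquad(\|x\|\leqslant1).
\end{equation}

Suppose that $\pi\in\X_0$ is not singular.
By polar decomposition, there is a partial isometry $V$ intertwining $\lambda$ and $\pi$ with $V^*V=R_q$ for a nonzero projection $q\in\M$.
Let $v=Vq$ and $c=\tau(q)^2/4$.
Take $g_k$ and $A_k$ from \Cref{lem one-vector} with $\varepsilon=1/k$, and put $B_k=VA_kV^*$.
Since $[\pi(g),B_k]=V[\lambda(g),A_k]V^*$ and $V^*v=q$, we have
\begin{equation*}
\partial_\pi(B_k)\leqslant1/k,\qquad|\langle[\pi(g_k),B_k]v,v\rangle|\geqslant c.
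\end{equation*}
Fix $t>0$. Then $\pi_k=e^{-itB_k}\pi e^{itB_k}\to\pi$.
By $(*)$, there are contractive intertwiners $Y_k$ from $\lambda$ to $\pi_k$ that converge weakly to $V$.
As $\|v\|_2=\|q\|_2$, it follows that $Y_kq\to v$ and $Y_k^*v\to q$ in norm.
Consequently,
\begin{equation*}
\langle\pi_k(g_k)v,v\rangle=\langle\lambda(g_k)q,Y_k^*v\rangle+o(1)=\langle\pi(g_k)v,v\rangle+o(1).
\end{equation*}
Now \eqref{equ Taylor} gives $ct\leqslant2t^2$, which is false for small $t$.

Suppose next that $\Gamma$ is ICC and that $\pi\in\X_0$ commutes with a projection $P\neq0,I$.
Choose unit vectors $v\in\operatorname{ran}P$ and $w\in\ker P$.
We claim that
\begin{equation}\label{equ separated}
\langle x_kv,w\rangle\to0
\end{equation}
whenever $\sigma_k\to\pi$ in $\X_\J$ and $x_k$ is a contraction in $\sigma_k(\Gamma)''$.
Indeed, $(*)$ gives contractions $U_k\in\sigma_k(\Gamma)'$ that converge weakly to $2P-I$.
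Then $U_kv\to v$ and $U_k^*w\to-w$ in norm, and the claim follows from $\langle x_kU_kv,w\rangle=\langle x_kv,U_k^*w\rangle$.

Choose $\sigma_k\to\pi$ with each $\sigma_k$ unitarily equivalent to $\lambda$.
By \Cref{lem two-vectors}, there are contractions $x_k\in\sigma_k(\Gamma)''$ and self-adjoint contractions $B_k$ with
\begin{equation*}
\partial_{\sigma_k}(B_k)\leqslant1/k,\qquad|\langle[x_k,B_k]v,w\rangle|\geqslant1/(20\kappa).
\end{equation*}
For fixed $t>0$, we also have $e^{-itB_k}\sigma_ke^{itB_k}\to\pi$.
So \eqref{equ separated} holds for both $x_k$ and $e^{-itB_k}x_ke^{itB_k}$.
By \eqref{equ Taylor}, $t/(20\kappa)\leqslant2t^2$, which is again false for small $t$.
\end{proof}

\begin{proof}[Proof of \Cref{thm main}]
The implications $(2)\Rightarrow(1)\Rightarrow(3)$ are immediate.
\Cref{prop generic} and Baire's theorem give $(3)\Rightarrow(4)$.
\Cref{lem admissible} and \Cref{prop wave} give $(4)\Rightarrow(2)$.
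The equivalence of (4) and (5) is \Cref{lem cohomology}.
\end{proof}

\begin{proof}[Proof of \Cref{thm singular}]
The first assertion is \Cref{prop generic}.
For the converse, suppose that every function in $D_p(\Gamma)$ is bounded, and let $\pi\in\X_{\mathcal S_p}$.
We show that $\pi$ is not singular.
This follows from \Cref{thm main} if $p\geqslant2$, and from \Cref{prop closed} if $\Gamma$ is nonamenable.

Let $p<2$ and let $\Gamma$ be amenable.
Then $\beta_1^{(2)}(\Gamma)=0$ by \cite{CG}, and $\Gamma$ is not virtually $\mathbb Z$ by \Cref{lem cohomology}.
Hence \Cref{thm main} applies with $\J=\mathcal S_2$, unless $\Gamma$ has a finite-index subgroup $\langle z_1,z_2\rangle\cong\mathbb Z^2$.
In that case, the commuting pairs $(\operatorname{Re}\pi(z_j))_{j=1,2}$ and $(\operatorname{Re}\lambda(z_j))_{j=1,2}$ agree modulo $\mathcal S_p\subseteq\mathcal C_2^-$.
By Voiculescu's theorem \cite{V79,V81}, their Lebesgue absolutely continuous parts are unitarily equivalent, and so both are nonzero.
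Thus the restriction of $\pi$ to $\mathbb Z^2$ is not singular, and neither is $\pi$.
\end{proof}

The ICC assumption in \Cref{thm singular} is necessary.
If $z\in\mathbb C\Gamma$ is the sum of a nontrivial finite conjugacy class and $\pi$ is irreducible, then $\pi(z)$ is scalar.
But $\lambda(z)$ is not scalar modulo compact operators, since $\M$ contains no nonzero compact operator.

\section{Trace-class perturbations and critical ideals}\label{sec critical}

\subsection{The trace class}

\begin{proof}[Proof of \Cref{thm trace}]
The hypothesis is equivalent to $\overline H{}^1(\Gamma,\ell^2)=0$; see \cite{BeV}.
Since $\mathcal S_1\subseteq\mathcal S_2$, \Cref{thm main} applies unless $\Gamma$ has growth of degree at most $2$.
In the remaining case, $\Gamma$ has a normal subgroup $Z$ of finite index isomorphic to $\mathbb Z$ or $\mathbb Z^2$.
Let $\Gamma_0$ be the centralizer of $Z$, fix $z\in Z\setminus\{e\}$, and let $\pi\equiv\sigma\pmod{\mathcal S_1}$.

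The unitary $\sigma(z)$ has absolutely continuous spectrum on $\HH_{\ac}(\sigma)$.
By the unitary form of the Kato--Rosenblum theorem \cite{BK}, the limit $Wv=\lim_{n\to+\infty}\pi(z)^{-n}\sigma(z)^nv$ exists for $v\in\HH_{\ac}(\sigma)$.
For $h\in\Gamma_0$, we have
\begin{equation*}
W\sigma(h)v-\pi(h)Wv=\lim_n\pi(z)^{-n}(\sigma(h)-\pi(h))\sigma(z)^nv=0,
\end{equation*}
because $\sigma(z)^nv\to0$ weakly and $\sigma(h)-\pi(h)$ is compact.
The absolutely continuous subspaces for $\Gamma$ and $\Gamma_0$ coincide.
As in \Cref{prop wave}, it follows that $W$ is a $\Gamma_0$-equivariant unitary from $\HH_{\ac}(\sigma)$ onto $\HH_{\ac}(\pi)$.

An element with finite conjugacy class centralizes a finite-index subgroup of $Z$, and hence all of $Z$.
Therefore the center of $\M$ lies in $\lambda(\Gamma_0)''$.
For each central projection $q\in\M$, the unitary $W$ maps $q\HH_{\ac}(\sigma)$ onto $q\HH_{\ac}(\pi)$.
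Restriction to $\Gamma_0$ multiplies the Murray--von Neumann dimension by $[\Gamma:\Gamma_0]$, so these two $\M$-modules have the same dimension.
Thus $\sigma_{\ac}$ and $\pi_{\ac}$ have the same center-valued dimension, and they are unitarily equivalent.
\end{proof}

The following counterexample is a direct consequence of the construction of Julg and Valette \cite{JV}.
It may be compared with the change of multiplicity in \cite[Theorem~1.2]{MSW}.

\begin{proposition}\label{prop ends}
If $\Gamma$ has infinitely many ends, then there are representations $\pi$ and $\sigma$ with inequivalent absolutely continuous parts such that every $\pi(g)-\sigma(g)$ has finite rank.
\end{proposition}

\begin{proof}
By Stallings's theorem, $\Gamma$ is a nontrivial amalgam $G_1*_HG_2$ or an HNN extension $G_1*_H$ with $H$ finite.
Let $\mathsf V$ and $\mathsf E$ be the vertex and edge sets of the Bass--Serre tree, and fix a root.
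Send each other vertex to the first edge on its path to the root, and send the root to $1\in\mathbb C$.
This defines a unitary $\ell^2(\mathsf V)\to\ell^2(\mathsf E)\oplus\mathbb C$.
Changing the root changes it only along a finite path, so it is equivariant modulo finite-rank operators.

For a subgroup $G$, the representation $\ell^2(\Gamma/G)$ is absolutely continuous of dimension $1/|G|$ if $G$ is finite, and singular otherwise.
So the absolutely continuous part of $\ell^2(\mathsf E)\oplus\mathbb C$ has dimension $1/|H|$.
That of $\ell^2(\mathsf V)$ has dimension $1/|G_1|+1/|G_2|$ for an amalgam, and $1/|G_1|$ for an HNN extension.
Equality would force $[G_1:H]=[G_2:H]=2$ or $G_1=H$, respectively, and $\Gamma$ would have two ends.
\end{proof}

\subsection{Critical ideals}

Let $B_r$ be the ball of radius $r$ in $\Gamma$, and put $V(r)=|B_r|$.

\begin{lemma}\label{lem radial}
Suppose that $d_\J$ is bounded. Then $\J\subseteq\mathcal C_\infty^-$.
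If $V(r)=O(r^d)$, then $\J\subseteq\mathcal C_d^-$.
\end{lemma}

\begin{proof}
Let $a\in\ell_\J$ be a nonnegative nonincreasing sequence, and put $f(g)=\sum_{r=1}^{|g|}a_{V(r)}$.
Enumerate $\Gamma$ in order of increasing length.
If $g$ is the $k$-th element, then $|\nabla f(s,g)|\leqslant a_{V(|g|)}\leqslant a_k$.
Hence $f\in D_\J(\Gamma)$, and so $\sum_ra_{V(r)}<\infty$.
Since $V(r)\leqslant(|S|+1)^r$, the condensation test gives $\sum_ka_k/k<\infty$.
If $V(r)=O(r^d)$, it gives $\sum_ka_kk^{-1+1/d}<\infty$.
\end{proof}

\begin{proof}[Proof of \Cref{cor examples}]
By \Cref{thm singular}, the Kato--Rosenblum property modulo $\J$ implies that $d_\J$ is bounded.
\Cref{lem radial} then gives the necessity statements in (1) and (4).
Note also that the property passes to smaller ideals.

For sufficiency in (1), we verify condition (4) of \Cref{thm main} for $\mathcal C_d^-$ by the usual chain of Poincar\'e inequalities.
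Recall that $V(r)$ is comparable to $r^d$.
Let $f\in D_{\mathcal C_d^-}(\Gamma)$, let $a$ be the nonincreasing rearrangement of $|\nabla f|$, and let $f_r(g)$ be the mean of $f$ on $B_rg$.
If $|g'g^{-1}|\leqslant r$, then writing elements of $B_{4r}$ as words in $S$ gives
\begin{align*}
|f_r(g)-f_{2r}(g')|
&\leqslant\frac1{V(r)V(2r)}\sum_{h\in B_{4r}}\sum_{x\in B_rg}|f(hx)-f(x)|\\
&\leqslant\frac{4rV(4r)}{V(r)V(2r)}\sum_{s\in S}\sum_{y\in B_{5r}g}|\nabla f(s,y)|
\leqslant Cr^{1-d}\sum_{k\leqslant Cr^d}a_k.
\end{align*}
The sum of the last expression over $r=1,2,4,\ldots$ is at most $C'\sum_ka_kk^{-1+1/d}$.
Taking $g'=g$, we see that $|f(g)-f_{2^m}(g)|$ is bounded uniformly in $g$ and $m$.
Taking $g'=e$ and $r=2^m\geqslant|g|$, we conclude that $f$ is bounded.

In (2), Pansu's computation shows that $\overline H{}^1(\Gamma,\ell^p)=0$ exactly when $p\leqslant n-1$; see \cite{Pansu,CT}.
In (3), this cohomology vanishes for all $p>1$ by \cite{Gournay,Tessera}.
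Both statements now follow from \Cref{thm main}.

For (4), let $\pi\equiv\sigma\pmod{\mathcal C_\infty^-}$.
Apply \Cref{prop product} to $\sigma_{\ac}$, $\pi$, and the inclusion $X$ of $\HH_{\ac}(\sigma)$.
We obtain an intertwiner $Y$ such that $Y^*Y-I$ is compact.
This operator commutes with $\sigma_{\ac}$, so it is zero by \Cref{lem average}.
Thus $\sigma_{\ac}$ embeds in $\pi_{\ac}$.
By symmetry and the Schr\"oder--Bernstein theorem for representations, they are unitarily equivalent.
\end{proof}

\section{Reducible operators}\label{sec reducible}

We first construct an operator whose commutant modulo the Macaev ideal consists only of compact perturbations of scalars.

\begin{proposition}\label{prop rigid}
There are self-adjoint operators $T_1,T_2$ on an infinite-dimensional Hilbert space and a constant $C_0$ with the following property.
If $X$ is bounded and $\delta=\max_j\|[T_j,X]\|_\infty^-<\infty$, then there is $c\in\mathbb C$ such that $X-cI$ is compact and $\|X-cI\|\leqslant C_0\delta$.
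\end{proposition}

\begin{proof}
Let $\sigma$ be the representation of $\mathbb F_2\times\mathbb F_2$ on $\ell^2(\mathbb F_2)$ by left and right translations.
It is irreducible because $\mathbb F_2$ is ICC, and its restriction to each factor is regular.
Let $U_1,\ldots,U_4$ be the images of the four standard generators.
On $\ell^2(\mathbb F_2)\otimes\mathbb C^6$, with matrix units $\{e_{ij}\}_{i,j=0}^5$, define
\begin{align*}
T_1&=\sum_{j=0}^5jI\otimes e_{jj},\\
T_2&=\sum_{j=1}^5I\otimes(e_{0j}+e_{j0})+\sum_{j=1}^4(U_j\otimes e_{j,j+1}+U_j^*\otimes e_{j+1,j}).
\end{align*}
Each $I\otimes e_{jj}$ is a polynomial in $T_1$.
Cutting $T_2$ by these projections shows that all $I\otimes e_{ij}$ and all $U_j^{\pm1}\otimes I$ are polynomials in $T_1$ and $T_2$.
Their commutators with $X$ therefore have Macaev norm at most $C\delta$.

Let $X_0$ be the $(0,0)$ entry of $X$.
Then $\|[U_j^{\pm1},X_0]\|_\infty^-\leqslant C\delta$.
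By \Cref{prop product} with $\pi=\sigma$, the operator $X_0$ differs from a scalar by a compact operator of norm at most $C'\delta$.
The proposition now follows from the identity
\begin{equation*}
X_0\otimes I-X=\sum_{j=0}^5[I\otimes e_{j0},X](I\otimes e_{0j}).\qedhere
\end{equation*}
\end{proof}

The other direction rests on two ideas of Voiculescu: the quasicentral modulus vanishes beyond the Macaev ideal \cite{V90}, and its vanishing allows absorption modulo the ideal \cite{V79}.
We include a direct proof of the form that we need.

\begin{lemma}\label{lem projection}
Suppose that $\J\not\subseteq\mathcal C_\infty^-$.
For self-adjoint contractions $T_1,T_2$ on an infinite-dimensional space $\HH$ and $\varepsilon>0$, there is a projection $P\neq0,I$ with $\|[T_j,P]\|_\J\leqslant6\varepsilon$ for $j=1,2$.
\end{lemma}

\begin{proof}
Let $\rho$ be a unital representation of $C^*(I,T_1,T_2)$ that annihilates the compact operators in this algebra and has a cyclic unit vector $\xi$.
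Let $\mathcal K_m$ be the span of the vectors obtained from $\xi$ by words of length at most $m$ in $\rho(T_1),\rho(T_2)$.
Let $Q_m$ be the projection onto $\mathcal K_m\ominus\mathcal K_{m-1}$, where $\mathcal K_{-1}=0$.
Then $\sum_mQ_m=I$, $\operatorname{rank}Q_m\leqslant2^m$, and $Q_l\rho(T_j)Q_m=0$ for $|l-m|>1$.

By hypothesis and scaling, there is a positive nonincreasing sequence $a$ with $\|a\|_\J\leqslant\varepsilon$ and $\sum_ma_{2^m}=\infty$.
Put $t_m=\sum_{i=1}^ma_{2^i}$.
Let $\gamma(t)=(\gamma_r(t))_r$, $t\geqslant0$, be the curve in the unit sphere of real $\ell^2$ that runs at unit speed along the quarter circles joining consecutive basis vectors.
Since $t_m\to\infty$, the operators $E_r=\sum_m\gamma_r(t_m)Q_m$ have finite rank. Moreover, $\sum_rE_r^2=I$.

By Voiculescu's theorem \cite{V76}, the pair $(T_j)$ is unitarily equivalent to a compact perturbation of $(T_j\oplus\rho(T_j)\oplus\rho(T_j)\oplus\cdots)$.
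Using sufficiently remote summands, we obtain isometries $V_r$ with orthogonal ranges that do not span $\HH$, such that
\begin{equation*}
\sum_r\|T_jV_r-V_r\rho(T_j)\|\operatorname{rank}E_r\leqslant\varepsilon\qquad(j=1,2).
\end{equation*}
Then $V=\sum_rV_rE_r$ is a nonsurjective isometry.
With $Z_m=\sum_r\gamma_r(t_m)V_r$, we have
\begin{equation*}
T_jV-V\rho(T_j)=\sum_r(T_jV_r-V_r\rho(T_j))E_r+\sum_{|l-m|=1}(Z_m-Z_l)Q_l\rho(T_j)Q_m
\end{equation*}
on the dense subspace $\bigcup_m\mathcal K_m$.
The first sum has trace norm at most $\varepsilon$.
In the second sum, the terms with $l=m+1$ have mutually orthogonal initial spaces and mutually orthogonal ranges.
The $m$-th of them has rank at most $2^m$ and norm at most $t_{m+1}-t_m=a_{2^{m+1}}$.
Their sum therefore has $\J$-norm at most $\|a\|_\J\leqslant\varepsilon$.
The terms with $m=l+1$ are estimated in the same way.
Hence $\|T_jV-V\rho(T_j)\|_\J\leqslant3\varepsilon$, and we take $P=VV^*$.
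\end{proof}

\begin{proof}[Proof of \Cref{thm reducible}]
Suppose that $\J\not\subseteq\mathcal C_\infty^-$, and let $T$ be any operator.
By \Cref{lem projection}, there are projections $P\neq0,I$ with $\|[T,P]\|_\J$ arbitrarily small.
The reducible operator $PTP+(I-P)T(I-P)$ differs from $T$ by at most $2\|[T,P]\|_\J$ in the $\J$-norm.

Now let $T=T_1+iT_2$, with $T_1,T_2$ from \Cref{prop rigid}, and let $K\in\mathcal C_\infty^-$.
If a projection $P$ commutes with $T+K$, then $\|[T_j,P]\|_\infty^-\leqslant2\|K\|_\infty^-$.
Hence $P-cI$ is compact and has norm at most $2C_0\|K\|_\infty^-$ for some scalar $c$.
Compactness shows that $P$ or $I-P$ has finite rank.
A projection other than $0$ and $I$ is at distance $1/2$ from the scalars, so $T+K$ is irreducible whenever $\|K\|_\infty^-<1/(4C_0)$.
If $\J\subseteq\mathcal C_\infty^-$, the inclusion is bounded by the closed graph theorem.
Thus $T$ has no reducible perturbation of sufficiently small $\J$-norm.
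\end{proof}

\end{document}
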